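\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{A sharp bound for pseudorandom Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mubayi and Verstra\"ete showed that an $F$-free pseudorandom graph yields a lower bound on the
Ramsey number $r(F,t)$. For all pseudorandom graphs of polynomially small density, we remove a
logarithmic loss from their theorem, making it best possible up to constant factors. Together with
the $K_4$-free graphs of Han, Ihringer and Van Maldeghem, this gives
$r(4,t)=\Theta(t^3/\log^2 t)$.

We also improve the lower bounds on $r(C_\ell,t)$ for $\ell\in\{4,6,10\}$, and determine the order
of magnitude of $r(s_1,\dots,s_k,t)$ whenever every $s_i$ is $3$ or $4$.
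\end{abstract}

\section{Introduction}

For a graph $F$, let $r(F,t)$ denote the least $N$ for which each $N$-vertex graph contains a copy
of $F$ or $t$ pairwise non-adjacent vertices, and put $r(s,t)=r(K_s,t)$. For fixed $s\ge4$, the
best bounds to date are
\begin{equation}\label{known}
\frac{t^{s-1}}{(\log t)^{s-2+o(1)}}\le r(s,t)\le O\Bigl(\frac{t^{s-1}}{(\log t)^{s-2}}\Bigr).
\end{equation}
The upper bound, valid also for $s=3$, is due to Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}. A lower
bound of order $t^{s-1}/(\log t)^{2s-4}$ was proved by Mattheus and Verstra\"ete~\cite{MaV} for
$s=4$ and by Brada\v{c}~\cite{Br} for all $s$. The lower bound in (\ref{known}) was obtained in
preprints of OpenAI~\cite{OA} for $s\ge5$, from which Chen~\cite{Chen} and Lin and Zhang~\cite{LZ}
deduced the case $s=4$. Among all $s\ge3$, the order of magnitude of $r(s,t)$ has been known only
for $s=3$, by the theorem of Kim~\cite{Kim}. Here we determine it for $s=4$.

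\medskip

A $d$-regular graph on $n$ vertices is an {\em $(n,d,\lambda)$-graph} if all of its eigenvalues
after the first lie in $[-\lambda,\lambda]$. The main theorem of Mubayi and
Verstra\"ete~\cite{MV} derives from an $F$-free $(n,d,\lambda)$-graph the bound
$r(F,t)=\Omega(dt/\lambda)$ at $t=\lceil 2(n/d)\log^2 n\rceil$. The square on the logarithm comes
from a count of independent sets due to Alon and R\"odl~\cite{AR}. We show that a single logarithm
is enough.

\begin{thm}\label{main}
For every $\gamma\in(0,1)$ there is a constant $C$ with the following property. If there exists an
$F$-free $(n,d,\lambda)$-graph with $1\le d\le n^{1-\gamma}$, then for every integer
$t\ge C(n/d)\log n$,
\begin{equation}\label{mainbound}
r(F,t)>\min\Bigl\{n,\frac{dt}{6\lambda}\Bigr\}.
\end{equation}
\end{thm}

Han, Ihringer and Van Maldeghem~\cite[Theorem 1.1 and Proposition 3.1]{HIV} recently constructed,
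for every prime power $q\equiv2\pmod 3$, a $K_4$-free $(n,d,\lambda)$-graph with $n=q^5$,
$d=\Theta(q^4)$ and $\lambda=O(q^2)$. With these graphs, Theorem~\ref{main} closes the gap in
(\ref{known}) for $s=4$.

\begin{cor}\label{four}
As $t\to\infty$,
\[
r(4,t)=\Theta\Bigl(\frac{t^3}{\log^2t}\Bigr).
\]
\end{cor}

Indeed, take $\gamma=1/6$ and let $q$ be the largest odd power of $2$ for which
$t\ge C(n/d)\log n$. Then $q=\Theta(t/\log t)$, and (\ref{mainbound}) gives $r(4,t)=\Omega(q^2t)$.
The same calculation gives $r(s,t)=\Theta(t^{s-1}/\log^{s-2}t)$ for any $s\ge3$ such that
$K_s$-free $(n,d,\lambda)$-graphs with $d=\Theta(n^{1-1/(2s-3)})$ and $\lambda=O(\sqrt d)$ exist
for an increasing sequence of $n$ with bounded consecutive ratios. For $s=3$ such graphs were found
by Alon~\cite{A}, so we get another proof of Kim's theorem. For $s\ge5$ their existence is open.

\medskip

We turn to even cycles. The best lower bounds we know of for $\ell\in\{4,6,10\}$ are
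$r(C_\ell,t)=\Omega(t^{(\ell-1)/(\ell-2)}/\log^{2/(\ell-2)}t)$, due to Bohman and
Keevash~\cite{BK} for $\ell=4$ and to Mubayi and Verstra\"ete~\cite{MV} for $\ell\in\{6,10\}$.
Theorem~\ref{main} halves the exponent of the logarithm.

\begin{cor}\label{cycles}
As $t\to\infty$,
\[
r(C_4,t)=\Omega\Bigl(\frac{t^{3/2}}{\log^{1/2}t}\Bigr),\qquad
r(C_6,t)=\Omega\Bigl(\frac{t^{5/4}}{\log^{1/4}t}\Bigr),\qquad
r(C_{10},t)=\Omega\Bigl(\frac{t^{9/8}}{\log^{1/8}t}\Bigr).
\]
\end{cor}

As in~\cite{MV}, we use the polarity graphs of projective planes, generalized quadrangles and
generalized hexagons~\cite{BCN,LUW}. For $\ell=4,6,10$ respectively, these are $C_\ell$-free
graphs with loops having $n=\Theta(q^{\ell/2})$, $d=q+1$ and $\lambda\le\sqrt{3q}$. They exist for
all odd powers $q$ of $2$ in the first two cases, and of $3$ in the third. Our proof of
Theorem~\ref{main} uses only condition (\ref{norm}) below, which survives the deletion of loops if
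$\lambda$ is increased by $1$. Hence $r(C_\ell,t)=\Omega(t\sqrt q)$ with
$q^{\ell/2-1}=\Theta(t/\log t)$, as required.

\medskip

Finally, let $r(s_1,\dots,s_k,t)$ be the Ramsey number of the cliques $K_{s_1},\dots,K_{s_k},K_t$
in $k+1$ colors, where $s_i\ge3$, and put $a=\sum_i(s_i-2)$. Extending work of Alon and
R\"odl~\cite{AR}, He and Wigderson~\cite{HW} proved $r(s_1,\dots,s_k,t)=O(t^{a+1}/\log^at)$. They
also showed that suitable pseudorandom graphs give a lower bound of order $t^{a+1}/\log^{2a}t$.

\begin{cor}\label{multi}
For fixed $s_1,\dots,s_k\in\{3,4\}$, as $t\to\infty$,
\[
r(s_1,\dots,s_k,t)=\Theta\Bigl(\frac{t^{a+1}}{\log^at}\Bigr).
\]
\end{cor}

We claim no novelty when every $s_i$ is $3$; for that problem see the recent work of Andrades,
Campos and Morris~\cite{ACM}, which uses a random construction.

\medskip

The earlier work closest to Theorem~\ref{main}, apart from~\cite{AR,MV}, is~\cite{OA}, where the
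corresponding loss for cliques is reduced to $(\log t)^{o(1)}$. We understand that work to rely on
short descriptions of sparse configurations in projective spaces. Our proof also rests on short
descriptions of sparse sets, but obtains them from the eigenvalue bound alone and uses no result
of~\cite{OA}.

\section{Proof of Theorem \ref{main}}\label{sec:main}

Logarithms are natural, $\|\cdot\|$ is the operator norm, and $W[Y]$ is the principal submatrix of
$W$ indexed by $Y$. Theorem~\ref{main} follows from the next count. Alon and R\"odl~\cite{AR}
proved a bound of this form, with a larger constant in place of $1+\gamma$, for
$t\ge2(n/d)\log^2n$.

\begin{thm}\label{count}
For every $\gamma\in(0,1)$ there is a constant $C$ with the following property. Let $G$ be a graph
on $n\ge2$ vertices with adjacency matrix $A$, let $1\le d\le n^{1-\gamma}$, and suppose that the
matrix $W$ with entries $W_{xy}=A_{xy}-d/n$ satisfies
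\begin{equation}\label{norm}
\|W\|\le\lambda.
\end{equation}
Then for $t\ge C(n/d)\log n$, the number of independent sets of size $t$ in $G$ is at most
\[
\frac1{t!}\Bigl(\frac{(1+\gamma)\lambda n}{d}\Bigr)^t.
\]
\end{thm}

Every $(n,d,\lambda)$-graph satisfies (\ref{norm}). Fix $G$ as in Theorem~\ref{count}, with vertex
set $V$, and put
\[
Q=\frac nd,\qquad M=\lambda Q,\qquad m=\Bigl\lceil\frac{10}\gamma\Bigr\rceil+3,\qquad
\varepsilon=\frac1{(100m)^2},\qquad M_0=\frac M{1-\varepsilon}.
\]
Implied constants depend only on $\gamma$. We assume that $n$ is large in terms of $\gamma$, since
otherwise a large $C$ forces $t>n$. We also assume $M<n$, since otherwise the theorem is trivial.
Note that $Q\ge n^\gamma$, and that $M\ge1$ because $W_{xx}=-1/Q$.

For $Y\subseteq V$, let $d_Y(x)$ be the number of neighbors of $x$ in $Y$, and let
\[
Z(Y)=\{x\in V:d_Y(x)=0\}.
\]
Applying (\ref{norm}) to the indicator vector of $Y$ gives
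\begin{equation}\label{mix}
\sum_{x\in V}\Bigl(d_Y(x)-\frac{|Y|}Q\Bigr)^2\le\lambda^2|Y|,
\end{equation}
and so, for non-empty $Y$,
\begin{equation}\label{poor}
\Bigl|\Bigl\{x\in V:d_Y(x)\le\frac{|Y|}{2Q}\Bigr\}\Bigr|\le\frac{4M^2}{|Y|}.
\end{equation}
Call a non-empty set $S\subseteq V$ {\em sparse} if $d_S(x)\le\varepsilon|S|/Q$ for all $x\in S$.
If $S'$ is a non-empty subset of a sparse set $S$, then the entries of $W[S']$ sum to at most
$|S'|(\varepsilon|S|-|S'|)/Q$. Therefore
\begin{equation}\label{witness}
\|W[S']\|\ge\frac{|S'|-\varepsilon|S|}Q.
\end{equation}
In particular, sparse sets have size at most $M_0$. For an integer $1\le\sigma\le M_0$, define
$b=b(\sigma)=1+\log(M_0/\sigma)$, so that
\[
1\le b\le2\log n\qquad\text{and}\qquad\sigma\ge e^{-b}M.
\]
The heart of the paper is the following container theorem, proved in Section~\ref{sec:cont}.

\begin{thm}\label{cont}
For each integer $1\le\sigma\le M_0$ there is a family $\mathcal C_\sigma$ of at most $n^{O(bQ)}$
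sets, each of size at most $64e^bM$, such that for every sparse set $S$ of size $\sigma$, some
member of $\mathcal C_\sigma$ contains $Z(S)$.
\end{thm}

Inside a container we use the method of Kleitman and Winston~\cite{KW}.

\begin{lem}\label{kw}
Let $w,\beta\ge1$, and let $U\subseteq V$ be a set of size at most $e^\beta w$ with no sparse subset
of size greater than $w$. Then $U$ contains at most $n^{O(\beta Q)}w^k$ ordered independent sets of
size $k$.
\end{lem}

\begin{proof}
Fix an order on $V$. Given an independent set $I\subseteq U$, start with $Y=U$. While $|Y|>w$, the
set $Y$ is not sparse, so there is a first $v\in Y$ with $d_Y(v)>\varepsilon|Y|/Q$. If $v\notin I$,
delete $v$ from $Y$. If $v\in I$, record $v$ and delete it and its neighbors from $Y$. At most
$\lceil\beta Q/\varepsilon\rceil$ vertices are recorded. They determine the final set $Y$, which
contains all other vertices of $I$. There are $n^{O(\beta Q)}$ choices for the recorded vertices
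and their positions in the ordering of $I$, and at most $w$ choices for each other position.
\end{proof}

\noindent{\bf Proof of Theorem \ref{count}.}
Split an ordered independent set of size $t$ into its first $\lfloor t/2\rfloor$ vertices $I_1$ and
the remainder $I_2$. Let $S_i$ be a largest sparse subset of $Z(I_i)$, which exists since $I_i$
itself is a sparse subset, and let $\sigma_i=|S_i|$. We count the ordered sets with given values of
$\sigma_1$ and $\sigma_2$. Suppose $\sigma_1\le\sigma_2$, the other case being symmetric, and let
$b=b(\sigma_1)\ge b(\sigma_2)$.

Since $I_i\subseteq Z(S_i)$, some $U_i\in\mathcal C_{\sigma_i}$ contains $I_i$. There are
$n^{O(bQ)}$ choices for $(U_1,U_2)$, and $|U_i|\le64e^bM\le e^{7b}\sigma_1$. To count the choices
for $I_1$, apply Lemma~\ref{kw} to $U_1$ with $w=M_0$. Given $I_1$, to count the choices for $I_2$,
apply it to $U_2\cap Z(I_1)$ with $w=\sigma_1=e^{1-b}M_0$. For some $C_0=C_0(\gamma)$, the total is
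at most
\[
M_0^t\exp\bigl(C_0bQ\log n-(b-1)\lfloor t/2\rfloor\bigr)\le M_0^t\exp(C_0Q\log n),
\]
provided $\lfloor t/2\rfloor\ge C_0Q\log n$. There are at most $n^2$ pairs $(\sigma_1,\sigma_2)$,
and $M_0\le(1+\gamma/2)M$. So if $C$ is large, there are at most $((1+\gamma)M)^t$ ordered
independent sets of size $t$. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{main}.}
We sample as in~\cite{MV}. Let $G$ be $F$-free and satisfy (\ref{norm}), and keep each vertex
independently with probability $p=\min\{1,t/(6M)\}$. By Theorem~\ref{count}, the expected number of
surviving independent sets of size $t$ is at most $(2epM/t)^t<1$. Delete a vertex from each of them.
For some outcome more than $pn-1$ vertices remain, so $r(F,t)>pn$, which is (\ref{mainbound}). \qed

\medskip

\noindent{\bf Proof of Corollary \ref{multi}.}
The upper bound is in~\cite[Appendix B]{HW}. For the lower bound we superimpose random copies, as
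in~\cite{AR,HW}. For each $i$, take a $K_{s_i}$-free graph from~\cite{A} or~\cite{HIV} of density
$\Theta((\log t)/t)$, and blow up each vertex into $t^{a+1}$ vertices. This gives a $K_{s_i}$-free
$(n_i,d_i,\lambda_i)$-graph $G_i$ with
\[
t^{a+1}\le n_i\le t^{a+6}\qquad\text{and}\qquad
\lambda_i/d_i=O\bigl(((\log t)/t)^{s_i-2}\bigr).
\]
If the constant in the density is large enough, Theorem~\ref{count} applies to $G_i$ and $t$ with
$\gamma=1/(2a+12)$.

Let $N=\lfloor ct^{a+1}/\log^at\rfloor$ and choose independent uniformly random injections
$f_i:[N]\to V(G_i)$. Give each pair in $[N]$ the least color $i$ such that $f_i$ maps it to an
edge, and color $k+1$ if there is no such $i$. There is no $K_{s_i}$ in color $i$. The expected
number of copies of $K_t$ in color $k+1$ is at most $(eN/t)^t\prod_i(4\lambda_i/d_i)^t$, which is
less than $1$ for small $c>0$. \qed

\section{Random submatrices}

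Passing to a random principal submatrix reduces the norm of a matrix with small entries. When the
indices are kept independently, this is the random paving theorem of Bourgain and
Tzafriri~\cite{BT}; see also Tropp~\cite{Tr}. We need a version in which whole neighborhoods are
deleted at once. A {\em $\rho$-random} subset contains each element independently with
probability~$\rho$.

\begin{lem}\label{paving}
Let $n\ge3$, and let $W$ be a symmetric matrix of order at most $n$ with entries in $[-1,1]$ and
$\|W\|\le\lambda$. Let $X$ be a $\rho$-random subset of a finite set $T$, where $0<\rho<1$. For each
index $y$ of $W$, let $N_y\subseteq T$, and let certain sets $J\subseteq T$ be said to {\em mark}
$y$, in a way that depends only on $J\cap N_y$. Suppose that
\begin{itemize}
\item[\rm(i)] for each $y$, the set $X$ marks $y$ with probability at least $1-\delta$, and
\item[\rm(ii)] each $J\subseteq T$ with $|J|\le10\log^2n$ marks at most $h$ indices.
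\end{itemize}
Then the random set $Z=\{y:X\cap N_y=\emptyset\}$ satisfies
$\E\|W[Z]\|\le2(h+2\lambda\sqrt\delta+1)$.
\end{lem}

\begin{proof}
Expand functions of $X$ as $f=\sum_{J\subseteq T}\widehat f(J)\chi_J$ in the orthonormal
Fourier--Walsh basis
\[
\chi_J=\prod_{x\in J}\frac{1_{x\in X}-\rho}{\sqrt{\rho(1-\rho)}}.
\]
For $N\subseteq T$, let $e_N$ be the indicator of the event $X\cap N=\emptyset$. As
$e_N=\prod_{x\in N}(1-\rho-\sqrt{\rho(1-\rho)}\,\chi_{\{x\}})$,
\begin{equation}\label{coeff}
\widehat{e_N}(J)^2=(1-\rho)^{|N|}\,\Prob(X\cap N=J).
\end{equation}
We draw two consequences. First, with $\ell=10\log^2n$, Markov's inequality for $2^{|X\cap N|}$
gives
\begin{equation}\label{tail}
\sum_{|J|>\ell}\widehat{e_N}(J)^2\le(1-\rho)^{|N|}(1+\rho)^{|N|}2^{-\ell}\le2^{-\ell}.
\end{equation}
Second, suppose $f$ vanishes unless $y\in Z$. Then $f=e_{N_y}g$, where $g$ depends only on
$X\setminus N_y$, and so $\widehat f(J)=\widehat{e_{N_y}}(J\cap N_y)\,\widehat g(J\setminus N_y)$.
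By (\ref{coeff}) and (i),
\begin{equation}\label{unmarked}
\sum_{J\text{ not marking }y}\widehat f(J)^2\le\delta(1-\rho)^{|N_y|}\,\E g^2=\delta\,\E f^2.
\end{equation}

For matrix-valued functions of $X$, write
$\langle\Phi,\Psi\rangle=\E\,\mathrm{tr}(\Phi^{\mathsf T}\Psi)$ and
$|\Phi|^2=\langle\Phi,\Phi\rangle$. Let $D$ be the diagonal projection onto $Z$, and let $\Pi_J$ be
the diagonal projection onto the indices marked by $J$. Define
\[
\Phi_k=(DW)^kD\qquad\text{and}\qquad\Phi_k^*=\sum_J\chi_J\,\Pi_J\widehat{\Phi_k}(J).
\]
Clearly $|\Phi_k^*|\le|\Phi_k|$. Row $y$ of $\Phi_k$ vanishes unless $y\in Z$, so (\ref{unmarked})
gives $|\Phi_k-\Phi_k^*|\le\sqrt\delta\,|\Phi_k|$. Since $\Phi_{k+1}=DW\Phi_k$, it follows that
\begin{equation}\label{recur}
|\Phi_{k+1}|^2=\langle\Phi_{k+1},W\Phi_k\rangle
\le2\lambda\sqrt\delta\,|\Phi_{k+1}||\Phi_k|+\langle\Phi_{k+1}^*,W\Phi_k^*\rangle.
\end{equation}
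By Parseval's identity,
\[
\langle\Phi_{k+1}^*,W\Phi_k^*\rangle
=\sum_J\mathrm{tr}\Bigl(\widehat{\Phi_{k+1}}(J)^{\mathsf T}\,\Pi_JW\Pi_J\,\widehat{\Phi_k}(J)\Bigr).
\]
If $|J|\le\ell$, then $\|\Pi_JW\Pi_J\|\le h$ by (ii) and the bound on the entries. These terms
therefore contribute at most $h|\Phi_{k+1}||\Phi_k|$.

For the other terms, expand the matrix product defining $\Phi_k$. This writes $\Phi_k$ as a sum of
at most $n^{k+1}$ matrices, each zero except for one entry of the form $ce_N$ with $|c|\le1$ and
$N=N_{y_0}\cup\dots\cup N_{y_k}$. By (\ref{tail}), the part of $\Phi_k$ with $|J|>\ell$ has norm at
most $n^{k+1}2^{-\ell/2}$. As $\|W\|\le n$, the terms with $|J|>\ell$ contribute at most
$n^{k+2}2^{-\ell/2}|\Phi_{k+1}|$, which is at most $|\Phi_{k+1}|$ when $k\le\log n$.

With $\theta=h+2\lambda\sqrt\delta$, inequality (\ref{recur}) now gives
$|\Phi_{k+1}|\le\theta|\Phi_k|+1$ for $k\le\log n$. Since $|\Phi_0|\le\sqrt n$, for
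$k=\lceil\log n\rceil$ we obtain $|\Phi_k|\le\sqrt n(\theta+1)^k$. Finally $\Phi_k=(DWD)^k$, so
\[
\E\|W[Z]\|\le\bigl(\E\|W[Z]\|^{2k}\bigr)^{1/(2k)}\le|\Phi_k|^{1/k}\le\sqrt e\,(\theta+1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{cont}}\label{sec:cont}

We keep the notation of Section~\ref{sec:main}, fix $\sigma$ and $b=b(\sigma)$, and set
\[
K_*=(e^b\log n)^B,
\]
where $B$ is a sufficiently large constant depending only on $\gamma$.

The idea is to sample $O(bQ)$ vertices of a sparse set $S$ and discard the vertices with many
neighbors in the sample. Most of $S$ survives. Lemma~\ref{paving} shows that $W$ has small norm on
what is left, apart from a small exceptional set. By (\ref{witness}), {\em every} exceptional set
with this property contains much of $S$, so the sample alone locates a large part of $S$. The
hypotheses of Lemma~\ref{paving} can fail only if $S$ is concentrated on a few small clusters, and
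in that case we list the clusters instead. The next lemma makes this precise.

\begin{lem}\label{round}
Let $K_*\le K\le n/M$ and $1/(8\log n)\le\eta\le1/8$, and let $U\subseteq V$ have size at most $KM$.
Then there are
\begin{itemize}
\item a family $\mathcal A$ of at most $K^{O(Q\log(1/\eta))}$ sets of size at most $\sqrt K\,M$, and
\item a family $\mathcal B$ of at most $n^{O(bQ)}$ sets of size at most $K_*M$,
\end{itemize}
with the following property. If $S$ is sparse, $|S|=\sigma$ and $|S\cap U|\ge\sigma/2$, then some
member of $\mathcal A$ contains all but at most $2\eta\sigma$ vertices of $S\cap U$, or some member
of $\mathcal B$ contains at least $\sigma/8$ vertices of $S$.
\end{lem}

\begin{proof}
Since $d/\lambda=n/M\ge K\ge2$, the average degree of $G$ is at least $d-\lambda\ge d/2$. So some
row of $W$ has squared length at least $d/8$. Thus $\lambda^2\ge d/8$, and
\begin{equation}\label{lam}
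\lambda\ge K/8.
\end{equation}
By (\ref{mix}), at most $|U|/K^2\le M/K\le\eta\sigma$ vertices have more than $2K\lambda$ neighbors
in $U$. Remove them from $U$. From now on $G[U]$ has maximum degree at most $2K\lambda$ and
$|S\cap U|\ge3\sigma/8$, and a member of $\mathcal A$ may miss $\eta\sigma$ further vertices of
$S\cap U$.

Let $R=K^{\gamma/10}$, so that $2<R\le Q/2$. Below, $\tau$ always denotes a subset of $U$ with
$1\le|\tau|\le m$, and $Y_\tau$ is its set of common neighbors in $U$. Call $\tau$ {\em narrow} if
$|Y_\tau|<\lambda/R$. Put $P_\tau=\emptyset$ if $\tau$ is narrow, and otherwise put
\[
P_\tau=\{x\in U:d_{Y_\tau}(x)\ge|Y_\tau|/R\}.
\]
In the latter case (\ref{mix}) gives $|P_\tau|\le4R^2\lambda^2/|Y_\tau|$, so always
$|P_\tau|\le4R^3\lambda$.

Give each pair $(y,\tau)$ with $y\in Y_\tau$ the weight $(K/(8\lambda))^{|\tau|}$. By the degree
bound, the total weight is at most
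\[
KM\sum_{j=1}^m(K^2/4)^j\le K^{2m+1}M.
\]
For non-empty $T\subseteq U$, call $\tau$ and the pairs $(y,\tau)$ {\em heavy for $T$} if
$|P_\tau\cap T|\ge|T|/(4Q)$. Call $T$ {\em clustered} if the pairs that are heavy for $T$ have total
weight at least $M/K$. We divide the sets $S$ into two cases, and construct one family for each
case.

\medskip

\noindent{\bf Case 1.} {\em Every $T\subseteq S\cap U$ with $|T|\ge\eta\sigma$ is clustered.}

Draw $k=\lceil4Q\log(1/\eta)\rceil$ pairs $(y,\tau)$ independently, with probabilities proportional
to their weights, and take the union of the sets $P_\tau$. This experiment does not depend on $S$,
and the union has size at most $4R^3\lambda k\le20K^{3/10}M\log(1/\eta)\le\sqrt K\,M$.

As long as the uncovered part $T$ of $S\cap U$ has size at least $\eta\sigma$, the next pair is
heavy for $T$ with probability at least $K^{-2m-2}$. Since $(1-1/(4Q))^k\le\eta$, the union misses
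at most $\eta\sigma$ vertices of $S\cap U$ with probability at least $K^{-(2m+2)k}$. Repeat the
experiment $\lceil nK^{(2m+2)k}\rceil$ times. For a given $S$, all repetitions fail with probability
at most $e^{-n}$. There are at most $2^n$ sets $S$, so some outcome gives a family $\mathcal A$
that serves every $S$ in this case. It has the required size because $\log n\le Q$.

\medskip

\noindent{\bf Case 2.} {\em Some $T\subseteq S\cap U$ with $|T|\ge\eta\sigma$ is not clustered.}

We first define $\mathcal B$, without reference to $S$. Let $L=100m^2b$, and for $X\subseteq U$ let
$U_X=\{y\in U:d_X(y)\le b\}$. Call $X$ {\em useful} if $|X|\le12LQ$ and there is a set $H$ with
\begin{equation}\label{useful}
|H|\le K_*M\qquad\text{and}\qquad\|W[U_X\setminus H]\|\le e^{-7b}\lambda.
\end{equation}
For each useful $X$ fix one such set $H_X$, and let $\mathcal B$ consist of these sets. Then
$|\mathcal B|\le n^{O(bQ)}$.

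It is enough to find a useful $X\subseteq S$. Indeed, for such an $X$,
\[
\sum_{y\in S}d_X(y)=\sum_{x\in X}d_S(x)\le12L\varepsilon\sigma\le b\sigma/8,
\]
so $|S\cap U_X|\ge3\sigma/8-\sigma/8=\sigma/4$. If $S'=(S\cap U_X)\setminus H_X$ had size at least
$\sigma/8$, then (\ref{witness}) would give $\|W[S']\|\ge\sigma/(10Q)\ge e^{-b}\lambda/10$, contrary
to (\ref{useful}). Hence $|S\cap H_X|\ge\sigma/8$.

We find $X$ by sampling from $T$; heavy now means heavy for $T$. Let $H$ be the set of $y\in U$ for
which either $d_T(y)\le|T|/(2Q)$, or the heavy pairs $(y,\tau)$ have total weight at least $1/K$.
By (\ref{poor}), and since $T$ is not clustered,
\[
|H|\le\frac{4M^2}{\eta\sigma}+M\le(32e^b\log n+1)M\le K_*M.
\]
Let $\rho=LQ/|T|$. Then $4\rho\le32Le^b(\log n)/\lambda<K/(8\lambda)\le1$, using (\ref{lam}). We
apply Lemma~\ref{paving} to $W[U\setminus H]$ and a $\rho$-random set $X_0\subseteq T$. Here $N_y$
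is the set of neighbors of $y$ in $T$, and $J$ marks $y$ if $J\cap N_y$ contains a narrow set. Every
vertex marked by $J$ lies in $Y_\tau$ for some narrow $\tau\subseteq J$, so (ii) holds with
$h=(10\log^2n)^m\lambda/R$.

To verify (i), fix $y\in U\setminus H$, and couple $X_0$ so that it contains independent
$(\rho/m)$-random sets $X_1,\dots,X_m\subseteq T$. Try to choose $x_1\in X_1\cap N_y$. Having chosen
$\tau=\{x_1,\dots,x_{i-1}\}$, stop if $\tau$ is narrow or heavy, and otherwise try to choose
$x_i\in(X_i\cap N_y)\setminus P_\tau$. After the first choice $|Y_\tau|\le2K\lambda<R^{m-2}\lambda$,
and each later choice divides $|Y_\tau|$ by more than $R$. So if $m$ choices are made, $\tau$ is
narrow. Thus $X_0$ marks $y$ unless some choice is impossible or $X_0\cap N_y$ contains a heavy set.

At each attempt, at least $|T|/(4Q)$ elements of $N_y$ are eligible, because $|N_y|>|T|/(2Q)$ and
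the current $\tau$ is not heavy. The set $X_i$ misses them all with probability at most
$e^{-L/(4m)}=e^{-25mb}$. Also, as $\rho\le K/(8\lambda)$ and $y\notin H$, the expected number of
heavy subsets of $X_0\cap N_y$ is less than $1/K$. So (i) holds with $\delta=me^{-25mb}+1/K$.

By (\ref{lam}) and the choice of $B$, each of $h/\lambda$, $\sqrt\delta$ and $1/\lambda$ is at most
$e^{-20b}$. Writing $Z_0=(U\setminus H)\cap Z(X_0)$, we conclude from Lemma~\ref{paving} that
\begin{equation}\label{hard}
\E\|W[Z_0]\|\le e^{-10b}\lambda.
\end{equation}

It remains to pass from vertices with no neighbor in the sample to vertices with at most $b$. Let
$X$ be a $4\rho$-random subset of $T$. Given $X$, let $X'$ and $X''$ be independent $\frac12$-random
subsets of $X$, and take $X_0=X'\cap X''$, which is $\rho$-random. Let $D'$ and $D''$ be the
diagonal projections onto $(U\setminus H)\cap Z(X')$ and $(U\setminus H)\cap Z(X'')$. Both sets lie
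in $Z_0$, so $\|D'WD''\|\le\|W[Z_0]\|$. Moreover
\[
\E(D'WD''\mid X)=\Gamma W\Gamma,
\]
where $\Gamma$ is diagonal, with entry $2^{-d_X(y)}$ at $y\in U\setminus H$ and $0$ elsewhere. By
convexity and (\ref{hard}), $\E\|\Gamma W\Gamma\|\le e^{-10b}\lambda$. Since $\E|X|=4LQ$, Markov's
inequality provides an $X\subseteq T$ with $|X|\le12LQ$ and
$\|\Gamma W\Gamma\|\le3e^{-10b}\lambda$. The diagonal entries of $\Gamma$ on $U_X\setminus H$ are at
least $2^{-b}$, so
\[
\|W[U_X\setminus H]\|\le4^b\cdot3e^{-10b}\lambda\le e^{-7b}\lambda.
\]
Thus $X$ is useful, which proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{cont}.}
We build the family in three steps. Throughout, $S$ is an arbitrary sparse set of size $\sigma$.

\medskip

\noindent{\em Step 1: sets of size at most $K_*M$ containing $\sigma/8$ vertices of $S$.}
Let $K_j=(n/M)^{2^{-j}}$ and $\eta_j=2^{-j-3}$, and let $j_0\ge0$ be least with $K_{j_0}<K_*$. For
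$j<j_0$ we have $\log K_j\ge1$, so $2^j\le\log n$. Put $\mathcal U_0=\{V\}$. For $j<j_0$, apply
Lemma~\ref{round} with $K_j$ and $\eta_j$ to each member of $\mathcal U_j$, and let
$\mathcal U_{j+1}$ be the union of the resulting families $\mathcal A$. Members of $\mathcal U_j$
have size at most $K_jM$, and
\[
|\mathcal U_j|\le\exp\Bigl(O\Bigl(Q\log n\sum_{i\ge0}(i+3)2^{-i}\Bigr)\Bigr)=n^{O(Q)}.
\]
Let $\mathcal U$ be the union of $\mathcal U_{j_0}$ and all the families $\mathcal B$ that arise. It
has at most $n^{O(bQ)}$ members, each of size at most $K_*M$. Since $\sum_j2\eta_j\le1/2$, the
hypothesis $|S\cap U|\ge\sigma/2$ persists as long as the first alternative of Lemma~\ref{round}
holds. Hence some $U\in\mathcal U$ has $|S\cap U|\ge\sigma/8$.

\medskip

\noindent{\em Step 2: sets of size at most $34e^bM$ containing $\sigma/16$ vertices of $S$.}
For non-empty $U\in\mathcal U$, draw a sequence of $k=\lceil16Q\log K_*\rceil$ vertices of $U$
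uniformly and independently. Let $U'$ be the set of vertices of $U$ adjacent to at most $k/(4Q)$
terms of the sequence.

Suppose $T=S\cap U$ has size at least $\sigma/8$. With probability
$(|T|/|U|)^k\ge K_*^{-2k}$ all terms lie in $T$; condition on this event. As $S$ is sparse, at most
$4\varepsilon\sigma$ of its vertices are adjacent to more than $k/(4Q)$ terms, so
$|S\cap U'|\ge\sigma/16$. By Chernoff's inequality, a vertex $y$ with $d_T(y)>|T|/(2Q)$ lies in $U'$
with probability at most $e^{-k/(16Q)}\le1/K_*$. So by (\ref{poor}) and Markov's inequality,
$|U'|\le32e^bM+2M\le34e^bM$ with conditional probability at least $1/2$.

Repeat the experiment $\lceil2nK_*^{2k}\rceil$ times for each $U$, and keep the outcomes of size at
most $34e^bM$. By a union bound over $S$, as in Case 1, we obtain a family $\mathcal U'$ in which
every $S$ has a member $U'$ with $|S\cap U'|\ge\sigma/16$. Since $1\le b\le2\log n$,
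\[
k\log K_*=O\bigl(Q(b+\log\log n)^2\bigr)=O(bQ\log n),
\]
and therefore $|\mathcal U'|\le n^{O(bQ)}$.

\medskip

\noindent{\em Step 3: sets containing $Z(S)$.}
Let $\mathcal C_\sigma$ consist of the sets $\{x\in V:d_Y(x)\le|Y|/(2Q)\}$, taken over all
$Y=U'\cap Z(X)$ with $U'\in\mathcal U'$, $|X|\le17bQ$ and $|Y|\ge\sigma/16$. There are at most
$n^{O(bQ)}$ of them, and each has size at most $64e^bM$ by (\ref{poor}).

Given $S$, take $U'\in\mathcal U'$ with $|S\cap U'|\ge\sigma/16$, and start with $X=\emptyset$ and
$Y=U'$. While some $x\in Z(S)$ has $d_Y(x)>|Y|/(2Q)$, add $x$ to $X$ and delete its neighbors from
$Y$. No vertex of $S$ is ever deleted, so $|Y|\ge\sigma/16$ throughout. The process therefore stops
after at most $2Q\log(16\cdot34e^{2b})\le17bQ$ steps. The member of $\mathcal C_\sigma$ defined by
the final set $Y$ contains $Z(S)$. \qed

\section{Concluding remarks}

$\bullet$ Theorem~\ref{main} is best possible up to the constants. Comparing (\ref{mainbound}) for
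the graphs of~\cite{A} or~\cite{HIV} with the upper bound of~\cite{AKS} shows that
(\ref{mainbound}) can fail when $t=o((n/d)\log n)$. It also shows that at $t=\Theta((n/d)\log n)$
the right side cannot be multiplied by an unbounded factor.

\medskip

\noindent$\bullet$ Some restriction on the density is needed in Theorem~\ref{count}. Join two
non-zero vectors of $\mathbb F_2^{2k}$ if their symplectic product is $1$. This graph has
$n=4^k-1$, $d=2^{2k-1}$ and $\lambda=2^{k-1}$, so $M<2^k$. There are more than $2^{k^2/2}$ totally
isotropic subspaces of dimension $k$. If $2k\le t=O(k)$, then almost all sequences of $t$ vectors
in such a subspace consist of distinct non-zero vectors and span it. This gives at least
$2^{k^2/2-1}M^t$ ordered independent sets, which for large $k$ exceeds $(cM)^t$ for any fixed $c$.

\medskip

\noindent$\bullet$ We obtain no unconditional improvement of (\ref{known}) for $s\ge5$. The
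$K_s$-free graphs of Brada\v{c}~\cite{Br} do not have the eigenvalue bound that this would require.
By Theorem~\ref{main}, a construction of optimally dense pseudorandom $K_s$-free graphs would now
determine $r(s,t)$ up to a constant factor.

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers,
{\em J. Combin. Theory Ser. A} 29 (1980), 354--360.

\bibitem{A} N. Alon, Explicit Ramsey graphs and orthonormal labelings,
{\em Electron. J. Combin.} 1 (1994), R12.

\bibitem{AR} N. Alon and V. R\"odl, Sharp bounds for some multicolor Ramsey numbers,
{\em Combinatorica} 25 (2005), 125--141.

\bibitem{ACM} B. Andrades, M. Campos and R. Morris, On the multicolour Ramsey numbers $R(3,3,k)$,
arXiv:2609.28455.

\bibitem{BK} T. Bohman and P. Keevash, The early evolution of the $H$-free process,
{\em Invent. Math.} 181 (2010), 291--336.

\bibitem{BT} J. Bourgain and L. Tzafriri, On a problem of Kadison and Singer,
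{\em J. Reine Angew. Math.} 420 (1991), 1--43.

\bibitem{Br} D. Brada\v{c}, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen and A. Neumaier, {\em Distance-Regular Graphs},
Springer, 1989.

\bibitem{Chen} K. Chen, A note on the logarithmic exponent of Ramsey number $r(4,t)$,
arXiv:2610.15293.

\bibitem{HIV} J. Han, F. Ihringer and H. Van Maldeghem, Optimally pseudorandom $K_4$-free graphs,
arXiv:2609.32461.

\bibitem{HW} X. He and Y. Wigderson, Multicolor Ramsey numbers via pseudorandom graphs,
{\em Electron. J. Combin.} 27 (2020); arXiv:1910.06287.

\bibitem{Kim} J. H. Kim, The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$,
{\em Random Structures Algorithms} 7 (1995), 173--207.

\bibitem{KW} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles,
{\em Discrete Math.} 41 (1982), 167--172.

\bibitem{LUW} F. Lazebnik, V. A. Ustimenko and A. J. Woldar, Polarities and $2k$-cycle-free graphs,
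{\em Discrete Math.} 197/198 (1999), 503--513.

\bibitem{LZ} Q. Lin and Q. Zhang, The logarithmic exponent of the Ramsey number $r(4,t)$,
arXiv:2610.17891.

\bibitem{MaV} S. Mattheus and J. Verstra\"ete, The asymptotics of $r(4,t)$,
{\em Ann. of Math.} 199 (2024), 919--941.

\bibitem{MV} D. Mubayi and J. Verstra\"ete, A note on pseudorandom Ramsey graphs, arXiv:1909.01461.

\bibitem{OA} OpenAI, {\em The sharp logarithmic exponent of $r(5,t)$} and {\em Sharp logarithmic
exponents for fixed off-diagonal Ramsey numbers}, preprints, September 2026,
\texttt{github.com/openai/math}.

\bibitem{Tr} J. A. Tropp, The random paving property for uniformly bounded matrices,
{\em Studia Math.} 185 (2008), 67--82.

\end{thebibliography}

\end{document}
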